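\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}

\title[Optimal constants in fractional Faber--Krahn stability]{The fractional Faber--Krahn inequality with a stability constant of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the relative Faber--Krahn deficit of $(-\Delta)^s$ in $\R^n$ is at least $cs/n$ times the squared Fraenkel asymmetry, for all $n\ge2$ and $s\in(0,1)$, with $c$ absolute. More generally, we find the best stability constant, up to an absolute factor, for every subcritical fractional Poincar\'e--Sobolev inequality. For $n\ge3$ we also prove a stability inequality that holds with a single constant for all complete Bernstein functions of the Laplacian. This last statement is false in the plane. The proof replaces the Schwarz rearrangement of an extension by a pair of radial functions built from the asymmetry of its level sets.
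\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, $s\in(0,1)$ and $1\le q<2n/(n-2s)$. For an open set $\Omega\subset\R^n$ of finite positive measure and a function $\psi\ge0$ on $[0,\infty)$, put
\[
 \cE_\psi(u)=\frac1{(2\pi)^n}\int_{\R^n}\psi(|\xi|^2)|\widehat u|^2\,d\xi,\qquad
 \lambda_{\psi,q}(\Omega)=\inf\{\cE_\psi(u):u\in C_c^\infty(\Omega),\ \|u\|_q=1\}.
\]
When $\psi(r)=r^s$ we write $\cE_s$ and $\lambda_{s,q}$. Thus $\lambda_{s,2}$ is the first Dirichlet eigenvalue of $(-\Delta)^s$, and $1/\lambda_{s,1}$ is the fractional torsional rigidity. On balls, $\lambda_{s,q}(B)$ is proportional to $|B|^{-\kappa}$, where
\[
 \kappa=\frac{2s}n+\frac2q-1\in(0,2).
\]
The Faber--Krahn inequality says that $\lambda_{s,q}(\Omega)\ge\lambda_{s,q}(B_\Omega)$, where $B_\Omega$ is a ball of the same volume as $\Omega$. Its stability is measured by the Fraenkel asymmetry
\[
 \cA(\Omega)=\min_{x\in\R^n}\frac{|\Omega\triangle(B_\Omega+x)|}{|\Omega|}.
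\]

For the Laplacian, a remainder $c(n)\cA(\Omega)^2$ was obtained by Brasco, De Philippis and Velichkov \cite{BDV}, and with a computable constant by Guerra, Machado and Ramos \cite{GMR}. In the fractional case, Brasco, Cinti and Vita \cite{BCV} obtained the power $3/s$. Goldman, Novaga and Ruffini \cite[Theorems~1.1 and~1.2]{GNR} reached the sharp power $2$ for $q=1,2$, with a constant $c(n,s)$. Chen, Chen and Hua \cite[Theorems~1.4 and~1.6]{CCH} then covered every subcritical $q$, with a constant $c(n,s,q)$. They also showed that for $q=2$ and $s<s_0(n)$ one can take $c(n)s$. These quadratic estimates leave open how the constant depends on $n$, and how it behaves as $s\to1$ or as $q$ approaches the critical exponent. Our main result gives its order in all three parameters at once.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $n\ge2$, $s\in(0,1)$, $1\le q<2n/(n-2s)$ and all open sets $\Omega\subset\R^n$ with $0<|\Omega|<\infty$,
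\begin{equation}\label{eq:main}
 \frac{\lambda_{s,q}(\Omega)}{\lambda_{s,q}(B_\Omega)}-1\ge c\,\min\Big\{\frac sn,\ \kappa\Big\}\,\cA(\Omega)^2 .
\end{equation}
For each such triple $(n,s,q)$, the inequality is false with $c=5/2$.
\end{theorem}

For $q\le2$ the minimum is $s/n$. Hence the best constants in both theorems of \cite{GNR}, written for relative deficits, are of order $s/n$.

For $n\ge3$ the argument does not need the operator to be homogeneous. Recall that $\psi$ is a \emph{complete Bernstein function} if
\[
 \psi(r)=c_1+c_2r+\int_{(0,\infty)}\frac r{r+t}\,d\nu(t),\qquad c_1,c_2\ge0,\quad \nu\ge0,\quad\int\frac{d\nu(t)}{1+t}<\infty .
\]
Examples are $r^s$, $r+r^s$, $(r+1)^s-1$ and $\log(1+r)$. We write $\psi_\tau(r)=\psi(\tau r)$.

\begin{theorem}\label{thm:bernstein}
There is an absolute constant $c>0$ with the following property. Let $n\ge3$, let $\psi$ be a complete Bernstein function, and let $1\le q\le2$. Then every open set $\Omega\subset\R^n$ with $0<|\Omega|<\infty$ satisfies
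\begin{equation}\label{eq:bernstein}
 \lambda_{\psi,q}(\Omega)\ge\lambda_{\psi_\tau,q}(B_\Omega),\qquad \tau=1+\frac cn\cA(\Omega)^2 .
\end{equation}
In particular, for another absolute constant $c'>0$,
\begin{equation}\label{eq:smallerball}
 \lambda_{\psi,2}(\Omega)\ge\lambda_{\psi,2}(B'),\qquad\text{where $B'$ is a ball with }|B'|=\big(1-c'\cA(\Omega)^2\big)|\Omega| .
\end{equation}
\end{theorem}

This is sharp for each $\psi$ and $n$: on nearly spherical ellipsoids, the reverse of \eqref{eq:bernstein} holds with $c=5/2$. The hypotheses are also needed. Inequality \eqref{eq:smallerball} fails for $n=2$, and it fails in every dimension if all Bernstein functions are allowed; see Section~\ref{sec:optimal}. We do not determine the exact best constants, and we do not treat $n=1$.

\subsection*{Strategy of the proof}

Like \cite{BCV,GNR,CCH}, we study the horizontal level sets $E_{t,z}=\{U(\cdot,z)>t\}$ of an extension $U$ to the half-space. Let $m(t,z)$ be their volume, and let $Q(t,z)$ be the least volume that they leave outside a ball of volume $m$. From \cite{GMR} we take the idea that the horizontal P\'olya--Szeg\H{o} loss controls the variation of $Q$ from level to level. From \cite{GNR} we take the corresponding vertical estimate. In \cite{GNR,CCH} these bounds are then integrated towards $t=z=0$, using pointwise information on a comparison function in the ball. The constants depend on that information.

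We use $Q$ to build competitors instead. The energy of a radial function is a functional of its level volumes $m$. Its vertical part has density $m_z^2/|m_t|$, which is convex and one-homogeneous. Its horizontal part has density $m^{2-2/n}/|m_t|$, up to a constant, and for $n\ge3$ this is strictly concave along multiples of $m$. We replace $U$ by the two radial functions with level volumes
\[
 m\pm\eps(Q-km),
\]
where $k\in[0,1]$ is a constant. The P\'olya--Szeg\H{o} loss pays for the oscillation of $Q/m$. Concavity gains a multiple of $(Q/m-k)^2/n$, and the quantitative isoperimetric inequality gains a multiple of $(Q/m)^2/n$. Together they give a gain of order $k^2/n$ \emph{on every level}. The $q$-th power of the $L^q$ norm and the volume of the support are linear in $m$, so a suitable choice of $k$ finishes the proof. In the plane we use $\sqrt m$ in place of $m$ in the last term. No equation for $U$, boundary estimate or confinement of $\Omega$ is needed.

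The Kohler-Jobin inequality, used in \cite{BDV,GMR,GNR} to pass from torsion to the eigenvalue, would cost a further factor $2s/(n+2s)$. We therefore treat all $q$ directly. We also need the quantitative isoperimetric inequality with a constant of order $1/n$. The constant in \cite{FiMP} is smaller than this, so we include a proof.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up the extensions and their level sets. Section~\ref{sec:two} constructs the two competitors. The inequalities are proved in Section~\ref{sec:proofs}, and their optimality in Section~\ref{sec:optimal}. Appendix~\ref{app:iso} contains the isoperimetric estimate.

\section{Preliminaries and notation}\label{sec:prelim}

The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $I(m)=n\omega_n^{1/n}m^{1-1/n}$ for the perimeter of a ball of volume $m$. Comparing with concentric balls gives
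\begin{equation}\label{eq:Alip}
 \big||E|\cA(E)-|F|\cA(F)\big|\le2|E\triangle F| .
\end{equation}
The following estimate is proved in Appendix~\ref{app:iso}.

\begin{proposition}\label{prop:iso}
Every bounded set $E\subset\R^n$, $n\ge2$, of finite perimeter and positive measure satisfies
\[
 \Per(E)\ge I(|E|)\Big(1+\frac cn\cA(E)^2\Big).
\]
\end{proposition}

\subsection{Extensions}

Let $\psi$ be a complete Bernstein function. There are $R\in(0,\infty]$, a weight $\varrho>0$ and a locally finite measure $\mu$ on $[0,R)$ such that
\begin{equation}\label{eq:krein}
 \psi(r)=\inf\Big\{\int_0^R\varphi'^2\varrho\,dz+r\int_{[0,R)}\varphi^2\,d\mu:\ \varphi\in C_c^\infty([0,R)),\ \varphi(0)=1\Big\},\qquad r>0 .
\end{equation}
With $\varrho=1$, this is the variational form of Krein's correspondence \cite[Section~3.1 and Appendix~A]{KM}; compactly supported $\varphi$ are obtained by truncating the minimizer. For $\psi(r)=r^s$ we use instead the Caffarelli--Silvestre weights \cite{CS}:
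\[
 R=\infty,\qquad d\mu=\varrho\,dz=d_sz^{1-2s}dz,\qquad d_s=2^{2s-1}\frac{\Gamma(s)}{\Gamma(1-s)} .
\]
For a Lipschitz function $W$ with compact support in $\R^n\times[0,R)$, set
\[
 X(W)=\int_{[0,R)}\|\nabla_xW(\cdot,z)\|_2^2\,d\mu,\qquad Z(W)=\int_0^R\|W_z(\cdot,z)\|_2^2\,\varrho\,dz .
\]
Plancherel's theorem and \eqref{eq:krein} give
\begin{equation}\label{eq:trace}
 \tau X(W)+Z(W)\ge\cE_{\psi_\tau}(W(\cdot,0))\qquad(\tau>0).
\end{equation}
Since $\psi$ grows at most linearly, Lipschitz functions vanishing outside a ball or an ellipsoid are admissible test functions for that set.

Let $\cP$ be the class of continuous functions $U\ge0$ with compact support in $\R^n\times[0,R)$ which are affine on each of finitely many polyhedral cells covering the support, and satisfy $\nabla_xU\neq0$ on every cell where $U\not\equiv0$.

\begin{lemma}\label{lem:approx}
Let $v\in C_c^\infty(\Omega)$. There are $U_j\in\cP$, with traces $u_j=U_j(\cdot,0)$ and $S_j=\{u_j>0\}\subset\Omega$, such that
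\[
 |\Omega\setminus S_j|\to0,\qquad\|u_j\|_q\to\|v\|_q,\qquad\limsup_j\,(X+Z)(U_j)\le\cE_\psi(v).
\]
\end{lemma}

\begin{proof}
After adding a small multiple of a cutoff function, we may assume that $|\Omega\cap\{v=0\}|$ is as small as we wish. There is a smooth compactly supported $V$ with trace $v$ and $(X+Z)(V)$ arbitrarily close to $\cE_\psi(v)$. Indeed, take $\widehat V(\xi,z)=\widehat v(\xi)\sum_i\chi_i(\xi)\varphi_i(z)$ and cut off in $x$. Here $(\chi_i)$ is a finite radial partition of unity, fine on a large ball, and the $\varphi_i$ are almost optimal in \eqref{eq:krein} at the corresponding frequencies.

Let $V_h$ interpolate $V$ on a regular triangulation of mesh $h$, so that $V_h\to V$ in $W^{1,\infty}$. For all but finitely many $\eta>0$, the function $(|V_h|-\eta\sum_i|x_i|)_+$ belongs to $\cP$. Taking $h$ and $\eta$ small proves the lemma.
\end{proof}

\subsection{Level sets}

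Fix $U\in\cP$, extended by zero to all heights, with Lipschitz constant $L$. For $t,z\ge0$ put
\[
 E_{t,z}=\{U(\cdot,z)>t\},\qquad m(t,z)=|E_{t,z}|,\qquad Q(t,z)=\min_B|E_{t,z}\setminus B|=\tfrac12m\,\cA(E_{t,z}),
\]
where $B$ ranges over balls of volume $m$, and $Q=0$ if $m=0$.

On $\{U>0\}$ the horizontal gradient is bounded away from zero, and the level sets have uniformly bounded area. By coarea, $|E_{t,z}\setminus E_{t',z}|\le C_U(t'-t)$ for $t<t'$. Since $E_{t+L|z-z'|,z}\subset E_{t,z'}$, the map $(t,z)\mapsto\one_{E_{t,z}}\in L^1$ is Lipschitz. By \eqref{eq:Alip}, $m$ and $Q$ are Lipschitz on $[0,\infty)^2$.

We follow the notation of \cite{GNR}. On $\{m>0\}$, with $g=|\nabla_xU|$ and $h=U_z$, let
\[
 \alpha=\int_{\partial E_{t,z}}\frac1g,\qquad\beta=\int_{\partial E_{t,z}}g,\qquad\gamma=\int_{\partial E_{t,z}}\frac hg,\qquad\eta=\int_{\partial E_{t,z}}\frac{h^2}g,\qquad\cZ=\partial_z+\frac\gamma\alpha\partial_t ,
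\]
the integrals being taken with respect to $\Hn$. For generic $(t,z)$, the set $E_{t,z}$ is a polyhedron whose faces move with normal velocity $(h\,dz-dt)/g$. Hence $m_t=-\alpha$, $m_z=\gamma$ and $\cZ m=0$. By coarea,
\begin{equation}\label{eq:coarea}
 \|\nabla_xU(\cdot,z)\|_2^2=\int\beta\,dt,\qquad\|U_z(\cdot,z)\|_2^2=\int\eta\,dt .
\end{equation}
Here and below, statements that involve no $z$-derivative hold for \emph{every} $z$ (and almost every $t$). The others hold for almost every $z$. We shall also use
\begin{equation}\label{eq:crude}
 I(m)\le L\alpha,\qquad|\gamma|\le L\alpha,\qquad\eta\le L^2\alpha .
\end{equation}

\begin{lemma}\label{lem:radial}
Let $\widetilde m\ge0$ be Lipschitz and compactly supported on $[0,\infty)^2$. Suppose that $-\widetilde m_t\ge\theta(\widetilde m^{1-1/n}+|\widetilde m_z|)$ almost everywhere, for some $\theta>0$. Then there is a compactly supported Lipschitz function $W\ge0$ such that $\{W(\cdot,z)>t\}$ is the centered ball of volume $\widetilde m(t,z)$ for all $t,z\ge0$. Moreover,
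\[
 \|\nabla_xW(\cdot,z)\|_2^2=\int_{\{\widetilde m>0\}}\frac{I(\widetilde m)^2}{|\widetilde m_t|}\,dt,\qquad
 \|W_z(\cdot,z)\|_2^2=\int_{\{\widetilde m>0\}}\frac{\widetilde m_z^2}{|\widetilde m_t|}\,dt .
\]
\end{lemma}

\begin{proof}
Put $W(x,z)=|\{t>0:\widetilde m(t,z)>\omega_n|x|^n\}|$. For every $z$, the function $\widetilde m(\cdot,z)^{1/n}$ decreases at rate at least $\theta/n$ until it vanishes. So $W$ has the stated level sets and is Lipschitz in $x$. The hypothesis also gives $\widetilde m(t+|z-z'|/\theta,z')\le\widetilde m(t,z)$, so $W$ is Lipschitz in $z$.

The map $(t,z)\mapsto(\widetilde m(t,z),z)$ is locally bi-Lipschitz on $\{\widetilde m>0\}$. We may therefore differentiate $\widetilde m(W(x,z),z)=\omega_n|x|^n$ on $\{W>0\}$. This gives $|\nabla_xW|=I(\widetilde m)/|\widetilde m_t|$ and $W_z=\widetilde m_z/|\widetilde m_t|$. The volume element is $|\widetilde m_t|\,dt$, and the two formulas follow.
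\end{proof}

By \eqref{eq:crude} the lemma applies to $m$, and it produces the horizontal Schwarz rearrangement $U^*$. Since $\alpha\beta\ge\Per(E_{t,z})^2\ge I(m)^2$ and $\alpha\eta\ge\gamma^2$, we recover
\begin{equation}\label{eq:PS}
 X(U^*)\le X(U),\qquad Z(U^*)\le Z(U).
\end{equation}

\section{A P\'olya--Szeg\H{o} inequality with two competitors}\label{sec:two}

Throughout this section $U\in\cP$ is fixed.

\subsection{Derivatives of the asymmetry}

On $\{m>0\}$ define
\[
 a=\frac Qm\in[0,1],\qquad b=\frac{Q_t}{m_t},\qquad\Delta=\frac{\alpha\beta}{I(m)^2}-1\ge0 .
\]
The vertical estimate in the next lemma is that of \cite[Lemma~3.5]{GNR}. The horizontal one is a two-sided and dimension-free version of the estimates in \cite{GMR} and \cite[Lemma~3.1]{CCH}.

\begin{lemma}\label{lem:derivatives}
We have
\begin{equation}\label{eq:derivatives}
 |b|\le1,\qquad a^2\le Cn\Delta,\qquad(b-a)^2\le C\Delta,\qquad|\cZ Q|^2\le\alpha\eta-\gamma^2 .
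\end{equation}
\end{lemma}

\begin{proof}
Write $E=E_{t,z}$, $P=\Per(E)$ and $I=I(m)$. Let $B$ be an optimal ball for $Q$, and set
\[
 \Gamma=\partial E\setminus B,\qquad p=\Hn(E\cap\partial B)/I\in[0,1].
\]
Vary $(t,z)$, keeping the center of $B$ fixed and its volume equal to $m$. Then $|E\setminus B|$ touches $Q$ from above. It is differentiable, because a sphere meets the polyhedral set $\partial E$ in an $\Hn$-null set. Consequently, wherever the derivatives of $Q$ exist,
\[
 Q_t=-\int_\Gamma\frac1g+p\alpha,\qquad Q_z=\int_\Gamma\frac hg-p\gamma .
\]
Thus $b=\alpha^{-1}\int_\Gamma g^{-1}-p\in[-1,1]$ and $\cZ Q=\int_\Gamma(h-\gamma/\alpha)/g$. Cauchy--Schwarz gives the last inequality in \eqref{eq:derivatives}.

Let $D=P/I-1\ge0$ and $\chi=(\alpha\beta/P^2-1)^{1/2}$. Then $1+\Delta=(1+D)^2(1+\chi^2)$, so
\[
 2D+D^2+\chi^2\le\Delta .
\]
Proposition~\ref{prop:iso} gives $a^2\le CnD\le Cn\Delta$. By Cauchy--Schwarz for the probability measure $(\alpha g)^{-1}d\Hn$ on $\partial E$,
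\[
 \int_{\partial E}\Big|\frac1{\alpha g}-\frac1P\Big|\le\Big(\int_{\partial E}\frac1{\alpha g}\Big(1-\frac{\alpha g}P\Big)^2\Big)^{1/2}=\chi .
\]
Replacing $P$ by $I$ changes $\Hn(\Gamma)/P$ by at most $D$. Since $\Per(E\cup B)=\Hn(\Gamma)+(1-p)I$, it follows that
\[
 \Big|b-\Big(\frac{\Per(E\cup B)}I-1\Big)\Big|\le\chi+D .
\]
The sets $E\cup B$ and $E\cap B$ have volumes $(1+a)m$ and $(1-a)m$, and the sum of their perimeters is at most $P+I$. Applying the isoperimetric inequality to each of them, we get
\[
 a-\frac{2a}n\le(1+a)^{1-1/n}-1\le\frac{\Per(E\cup B)}I-1\le D+1-(1-a)^{1-1/n}\le D+a .
\]
Hence $|b-a|\le\chi+2D+2a/n$, and the square of the right-hand side is at most $C\Delta$.
\end{proof}

\subsection{The two competitors}

Let $\eps\in(0,1/8]$ be an absolute constant, fixed in the next proof. For $k\in[0,1]$ define
\begin{equation}\label{eq:zeta}
 \zeta=\begin{cases}\eps(Q-km)&\text{if }n\ge3,\\[2pt] \max\{-m,\ \eps(Q-k\sqrt m)\}&\text{if }n=2,\end{cases}
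 \qquad m_\pm=m\pm\zeta .
\end{equation}
These functions are Lipschitz. For $n=2$ and $k>0$, this is because $\zeta=-m$ where $m$ is small. Note that $0\le m_\pm\le2m$.

\begin{proposition}\label{prop:two}
Lemma~\ref{lem:radial} applies to $m_+$ and $m_-$. The resulting functions $W_\pm$ satisfy
\begin{equation}\label{eq:twoZ}
 \tfrac12\big(Z(W_+)+Z(W_-)\big)\le Z(U).
\end{equation}
If $n\ge3$, then
\begin{equation}\label{eq:twoX}
 \Big(1+\frac cnk^2\Big)\tfrac12\big(X(W_+)+X(W_-)\big)\le X(U).
\end{equation}
If $n=2$, then
\begin{equation}\label{eq:twoXplane}
 \tfrac12\big(X(W_+)+X(W_-)\big)+ck^2\iint\min\{1,|x|^{-2}\}\,|\nabla_xU^*|^2\,dx\,d\mu\le X(U).
\end{equation}
\end{proposition}

\begin{proof}
On $\{m>0\}$ put $f=\zeta/m$ and $f_1=\zeta_t/m_t$. Consider first the region $\{\zeta>-m\}$, which for $n\ge3$ is all of $\{m>0\}$. There
\begin{align*}
 f&=\eps(a-k),&f_1&=f+d,&d&=\eps(b-a)&&(n\ge3),\\
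 f&=\eps(a-k/\sqrt m)\in(-1,\eps],&f_1&=f/2+d,&d&=\eps(b-a/2)&&(n=2).
\end{align*}
In both cases $|f_1|\le3/4$, and Lemma~\ref{lem:derivatives} gives $d^2\le C\eps^2\Delta$. Since $\cZ\zeta=\eps\cZ Q$,
\begin{equation}\label{eq:mpm}
 -\partial_tm_\pm=\alpha(1\pm f_1),\qquad\partial_zm_\pm=\gamma(1\pm f_1)\pm\eps\cZ Q .
\end{equation}
On the remaining region $\{\zeta=-m\}$ we have $m_+=0$ and $m_-=2m$, and the derivatives agree with these formulas almost everywhere. The hypothesis of Lemma~\ref{lem:radial} now follows from \eqref{eq:crude}, \eqref{eq:derivatives} and \eqref{eq:mpm}. It remains to compare the densities in that lemma with those in \eqref{eq:coarea}.

\emph{Step 1: the vertical energy.} On $\{\zeta>-m\}$, the terms linear in $\cZ Q$ cancel and
\[
 \frac12\sum_\pm\frac{(\partial_zm_\pm)^2}{|\partial_tm_\pm|}=\frac{\gamma^2}\alpha+\frac{\eps^2|\cZ Q|^2}{\alpha(1-f_1^2)}\le\eta .
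\]
On $\{\zeta=-m\}$ the mean density is $\gamma^2/\alpha\le\eta$. This proves \eqref{eq:twoZ}.

\emph{Step 2: the horizontal energy for $n\ge3$.} We have $\beta=(1+\Delta)I(m)^2/\alpha$. The mean horizontal density of $W_\pm$ is $H\,I(m)^2/\alpha$, where
\[
 H=\frac12\sum_\pm\frac{(1\pm f)^{2-2/n}}{1\pm f_1}
 =\frac12\sum_\pm(1\pm f)^{-2/n}\Big(1\pm f\mp d+\frac{d^2}{1\pm f_1}\Big).
\]
The Taylor coefficients of $(1+f)^{1-2/n}$ of positive even order are negative. Hence
\[
 \frac12\sum_\pm(1\pm f)^{1-2/n}\le1-\frac1n\Big(1-\frac2n\Big)f^2\le1-\frac{f^2}{3n}.
\]
As $|f|\le1/8$, the terms linear in $d$ contribute at most $C|d||f|/n$. Young's inequality then gives
\[
 H\le1-\frac{f^2}{4n}+Cd^2\le1-\frac{\eps^2(a-k)^2}{4n}+\frac\Delta4 ,
\]
once $\eps$ is small enough. Since $\Delta\ge ca^2/n$ and $k^2\le2a^2+2(a-k)^2$, we obtain
\[
 H\le1-\frac cnk^2+\frac\Delta2
\]
for some $c\le1$. Therefore $(1+ck^2/n)H\le1+\Delta$. Multiplying by $I(m)^2/\alpha$ and integrating with respect to $dt\,d\mu$ proves \eqref{eq:twoX}.

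\emph{Step 3: the horizontal energy for $n=2$.} On $\{\zeta>-m\}$, for $\eps$ small enough,
\[
 H=\frac{1-ff_1}{1-f_1^2}=1+\frac{d^2-f^2/4}{1-f_1^2}\le1-\frac{f^2}4+\frac\Delta4 .
\]
There $k^2/m\le2a^2+2f^2/\eps^2\le C(\Delta+f^2)$. On $\{\zeta=-m\}$ only $W_-$ contributes, and $H=1/2$. In both regions, therefore,
\[
 H+ck^2\min\{1,1/m\}\le1+\Delta .
\]
Multiply by $I(m)^2/\alpha$, which is the horizontal density of $U^*$, and integrate. Since $m=\pi|x|^2$ on the corresponding level of $U^*$, this gives \eqref{eq:twoXplane}.
\end{proof}

\section{Proof of the stability inequalities}\label{sec:proofs}

For $U\in\cP$ we write $u=U(\cdot,0)$, $S=\{u>0\}$ and $w_\pm=W_\pm(\cdot,0)$. We always assume $u\not\equiv0$. The function $w_\pm$ vanishes outside a ball of volume $|S|\pm\zeta(0,0)$, and
\begin{equation}\label{eq:norms}
 \|w_\pm\|_q^q=\|u\|_q^q\pm q\int_0^\infty t^{q-1}\zeta(t,0)\,dt .
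\end{equation}
We also put $a_0=a(0,0)=\cA(S)/2$.

\subsection{Complete Bernstein functions}

\begin{proof}[Proof of Theorem~\ref{thm:bernstein}]
Let $U\in\cP$ with $S\subset\Omega$, and choose $k=a_0$. Then $\zeta(0,0)=0$, so both $w_+$ and $w_-$ are admissible for $B_\Omega$. Since $q\le2$, formula \eqref{eq:norms} and convexity give $\|w_+\|_q^2+\|w_-\|_q^2\ge2\|u\|_q^2$. With $\tau=1+ca_0^2/n$, Proposition~\ref{prop:two} and \eqref{eq:trace} yield
\[
 (X+Z)(U)\ge\frac12\sum_\pm(\tau X+Z)(W_\pm)\ge\frac12\sum_\pm\cE_{\psi_\tau}(w_\pm)\ge\lambda_{\psi_\tau,q}(B_\Omega)\,\|u\|_q^2 .
\]
Apply this to the functions of Lemma~\ref{lem:approx}. By \eqref{eq:Alip}, $\cA(S_j)\ge\cA(\Omega)/2$ for large $j$. As $\psi$ is nondecreasing, \eqref{eq:bernstein} follows.

Finally, $\lambda_{\psi_\tau,2}(B_\Omega)=\lambda_{\psi,2}(\tau^{-1/2}B_\Omega)$, and $\tau=1+c\cA(\Omega)^2/n$ satisfies $\tau^{-n/2}\le1-c'\cA(\Omega)^2$. This gives \eqref{eq:smallerball}.
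\end{proof}

\subsection{The fractional Laplacian}

Now let $\psi(r)=r^s$, so that $\cE_{\psi_\tau}=\tau^s\cE_s$. Let $\Lambda$ be the value of $\lambda_{s,q}$ on a ball of volume one. After dilating $(x,z)$ and multiplying $U$ by a constant, we may assume that
\begin{equation}\label{eq:normalization}
 |S|=1,\qquad\|u\|_q=1,\qquad(X+Z)(U)=(1+\delta)\Lambda .
\end{equation}
By \eqref{eq:trace} and \eqref{eq:PS}, $\delta\ge0$. In the plane we need to know that the horizontal energy does not escape to infinity.

\begin{lemma}\label{lem:plane}
Let $n=2$ and assume \eqref{eq:normalization} with $\delta\le s/16$. Then
\[
 \iint\min\{1,|x|^{-2}\}\,|\nabla_xU^*|^2\,dx\,d\mu\ge cs\Lambda .
\]
\end{lemma}

\begin{proof}
Put $u^*=U^*(\cdot,0)$. We have $\Lambda\le\cE_s(u^*)\le(X+Z)(U^*)\le(1+\delta)\Lambda$. By \eqref{eq:trace} with $\tau=2$,
\begin{equation}\label{eq:Xlower}
 X(U^*)\ge(2^s-1-\delta)\Lambda\ge s\Lambda/2 .
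\end{equation}
Let $V(\cdot,z)=P_z*u^*$ be the Caffarelli--Silvestre extension of $u^*$, where
\[
 P_z(x)=\frac s\pi\,\frac{z^{2s}}{(|x|^2+z^2)^{1+s}} .
\]
It minimizes $X+Z$ among functions with trace $u^*$. Hence, by orthogonality,
\[
 X(U^*-V)\le(X+Z)(U^*)-\cE_s(u^*)\le\delta\Lambda .
\]

The support of $u^*$ has area one, so $|\widehat{u^*}|\le\|u^*\|_1\le\|u^*\|_2$. The frequencies $|\xi|<1$ therefore carry at most a fraction $1/(4\pi)$ of $\|u^*\|_2^2$. It follows that $\|u^*\|_1^2\le\|u^*\|_2^2\le2\cE_s(u^*)\le4\Lambda$. For $|x|\ge2$, differentiating the kernel gives
\[
 |\nabla_xV(x,z)|\le Cs\|u^*\|_1(|x|^2+z^2)^{-3/2}.
\]
We also have $d_s\le C(1-s)/s$, and $\int_0^\infty z^{1-2s}(r^2+z^2)^{-3}dz\le r^{-4}/(1-s)$ for $r\ge1$. Thus, for $M\ge2$,
\[
 \iint_{|x|>M}|\nabla_xU^*|^2\,dx\,d\mu\le2\delta\Lambda+\frac{Cs\Lambda}{M^2}.
\]
For a sufficiently large absolute $M$, the right-hand side is at most $s\Lambda/4$. By \eqref{eq:Xlower}, the region $|x|\le M$ then carries horizontal energy at least $s\Lambda/4$.
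\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
By Lemma~\ref{lem:approx} and \eqref{eq:Alip}, it suffices to show, under \eqref{eq:normalization}, that
\begin{equation}\label{eq:goal}
 \delta\ge c\min\{s/n,\kappa\}\,a_0^2 .
\end{equation}
We may assume that $\delta\le s/16$.

For $k=0$ we have $\zeta\ge0$. For $k=1$ we have $\zeta(\cdot,0)\le0$, because $Q\le m\le\sqrt m$ at height zero. By continuity there is $k\in[0,1]$ for which the integral in \eqref{eq:norms} vanishes. For this $k$ we have $\|w_\pm\|_q=1$, and $w_\pm$ vanishes outside a ball of volume $1\pm\eps(a_0-k)$. Therefore
\begin{equation}\label{eq:convexity}
 \frac12\sum_\pm\cE_s(w_\pm)\ge\frac\Lambda2\sum_\pm\big(1\pm\eps(a_0-k)\big)^{-\kappa}\ge\Lambda\Big(1+\frac\kappa2\eps^2(a_0-k)^2\Big).
\end{equation}
If $n\ge3$, Proposition~\ref{prop:two} and \eqref{eq:trace} give
\[
 (1+\delta)\Lambda\ge\Big(1+\frac cnk^2\Big)^s\,\frac12\sum_\pm\cE_s(w_\pm).
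\]
If $n=2$, the same two results and Lemma~\ref{lem:plane} give
\[
 (1+\delta)\Lambda\ge\frac12\sum_\pm\cE_s(w_\pm)+csk^2\Lambda .
\]
In both cases \eqref{eq:convexity} yields
\[
 \delta\ge c\Big(\frac snk^2+\kappa(a_0-k)^2\Big).
\]
Since $a_0^2\le2k^2+2(a_0-k)^2$, this proves \eqref{eq:goal}.
\end{proof}

\begin{remark}
Let $\lambda_{\log}$ be the first Dirichlet eigenvalue of the operator with symbol $\log|\xi|^2$. For balls, $\lambda_{s,2}=1+s\lambda_{\log}+o(s)$ as $s\to0$ \cite[Theorem~1.5]{CW}. Apply \eqref{eq:main} to a fixed test function and let $s\to0$. This gives
\[
 \lambda_{\log}(\Omega)-\lambda_{\log}(B_\Omega)\ge\frac cn\cA(\Omega)^2,
\]
which specifies the dimensional constant in \cite[Corollary~1.7]{CCH}.
\end{remark}

\section{Optimality of the constants and of the hypotheses}\label{sec:optimal}

We use the same ellipsoids as \cite[Lemma~5.1]{GNR}, and keep track of the dimension.

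\begin{lemma}\label{lem:ellipsoid}
Let $L_t=\operatorname{diag}(e^t,e^{-t},1,\dots,1)$ and $\Omega_t=L_tB_1$. For every complete Bernstein function $\psi$,
\[
 \lambda_{\psi,q}(\Omega_t)\le\lambda_{\psi_\tau,q}(B_1),\qquad\text{where }\ \tau=1+\Big(\frac{\pi^2}4+o(1)\Big)\frac{\cA(\Omega_t)^2}n\quad\text{as }t\downarrow0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx}, \eqref{eq:trace} and \eqref{eq:PS}, the infimum on a ball can be taken over radial Lipschitz functions $v$. For these, concavity of $\psi$ and Jensen's inequality on spheres give
\[
 \cE_\psi(v\circ L_t^{-1})=\frac1{(2\pi)^n}\int\psi(|L_t^{-1}\xi|^2)|\widehat v|^2\,d\xi\le\cE_{\psi_\tau}(v),\qquad
 \tau=\frac{\operatorname{tr}L_t^{-2}}n=1+\frac{4t^2}n+O(t^4).
\]
The function $x\mapsto|\Omega_t\cap(B_1+x)|$ is even and log-concave, so $B_1$ is an optimal ball for $\cA(\Omega_t)$. The radial function of $\Omega_t$ is $1+t(\theta_1^2-\theta_2^2)+O(t^2)$. The mean of $|\theta_1^2-\theta_2^2|$ on the unit sphere is $4/(\pi n)$. Hence $\cA(\Omega_t)=4t/\pi+O(t^2)$.
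\end{proof}

Since $\pi^2/4<5/2$, this proves the sharpness claim made after Theorem~\ref{thm:bernstein}.

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:main}]
Suppose that $s/n\le\kappa$. As $\tau^s\le1+s(\tau-1)$, Lemma~\ref{lem:ellipsoid} shows that \eqref{eq:main} fails with $c=5/2$ on $\Omega_t$ for small $t$.

Suppose that $\kappa<s/n$. Let $\Omega$ be the union of two equal balls far apart. Then $\cA(\Omega)=1$. Testing on one of the balls shows that the relative deficit is at most $2^\kappa-1\le3\kappa/2$.
\end{proof}

\begin{proposition}
Let $\Omega\subset\R^n$ be bounded and open, and let $B'$ be any ball with $|B'|<|\Omega|$. Then $\lambda_{\psi,2}(\Omega)<\lambda_{\psi,2}(B')$ for all small $t>0$ in each of the following cases:
\begin{enumerate}
\item $n=2$ and $\psi$ is the complete Bernstein function $r/(r+t)$;
\item $n\ge2$ and $\psi$ is the Bernstein function $1-e^{-r/t}$.
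\end{enumerate}
\end{proposition}

\begin{proof}
For a bounded open set $G$, the number $1-\lambda_{\psi,2}(G)$ is the norm on $L^2(G)$ of convolution with the kernel of $1-\psi(-\Delta)$. In the two cases this kernel is
\[
 \frac t{2\pi}K_0(\sqrt t\,|x|)\qquad\text{and}\qquad\Big(\frac t{4\pi}\Big)^{n/2}e^{-t|x|^2/4},
\]
where $K_0$ is the modified Bessel function. Divide by $\frac t{4\pi}\log\frac1t$ and by $(t/4\pi)^{n/2}$, respectively. The kernels then converge to $1$ in $L^2_{\rm loc}$ as $t\to0$, so the rescaled norms converge to $|G|$.
\end{proof}

\appendix

\section{The dimensional constant in the isoperimetric inequality}\label{app:iso}

We prove Proposition~\ref{prop:iso}. In each fixed dimension the inequality holds with some constant by \cite{FMP,FiMP}. We may therefore assume that $N=n-1$ exceeds a large absolute constant.

The scheme is that of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for the Sobolev inequality. Near an optimizer, one applies the sharp inequality to the large part of the perturbation and a spectral gap to the remainder. Far from the optimizers one uses a continuous flow, an idea taken there from Christ \cite{Christ}. For the perimeter, the use of the spectral gap goes back to Fuglede \cite{Fug}.

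\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Let $B=B_1$, $|E|=|B|$ and $D=\Per(E)/\Per(B)-1$. We use the coordinates $y=|x|^N$ and $\theta=x/|x|$. We denote by $\langle\cdot\rangle$ and $\|\cdot\|$ the mean and the $L^2$ norm for the uniform probability measure $d\theta$ on $\mathbb S^N$. Then
\[
 dx=|B|\,\frac nN\,y^{1/N}dy\,d\theta .
\]
Translate $E$ so as to minimize
\[
 \Sigma=\frac1{|B|}\int_{E\triangle B}\min\{1,|y-1|\}\,dx=\frac1{|B|}\int(\one_E-\one_B)\min\{y,2\}\,dx .
\]
Then $\Sigma\le\cA(E)$, and the first-order condition for the minimum reads
\begin{equation}\label{eq:center}
 \Big\langle\theta\int_0^2\one_E\,y\,dy\Big\rangle=0 .
\end{equation}
Separating the shell $|y-1|<\sqrt\Sigma$ gives $\cA(E)^2\le C\Sigma$. In Steps 1--3 we show that there is an absolute $\eps_0>0$ such that
\begin{equation}\label{eq:local}
 nD\ge c\Sigma\qquad\text{whenever }0<\Sigma\le\eps_0 .
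\end{equation}

\emph{Step 1: the outer part.} Let $\xi\in(0,1)$ be a small absolute constant, chosen in Step 3. We have $|E\cap\{y>2\}|\le\Sigma|B|$. By averaging, there is $M\in(2,3)$ such that
\[
 |E\cap\{M<y<M+\xi\}|\le\xi\Sigma|B|,\qquad\Hn(\partial^*E\cap\{y=M\})=0 .
\]
Put $F=E\cap\{y<M\}$ and $E'=E\cap\{y>M\}$. On $\{y>M\}$ define
\[
 \vartheta=1-\sqrt{M/y},\qquad\Psi(x)=\vartheta^{2/N}x .
\]
The map $\Psi$ is a diffeomorphism onto $\R^n\setminus\{0\}$. It stretches tangential directions by $\vartheta^{2/N}$ and the radial direction by $\vartheta^{2/N-1}$, so its Jacobian is $\vartheta^{1+2/N}$. Let $\nu_r$ be the radial component of the outer normal of $E$. Then $\Psi$ multiplies the area element of $\partial^*E$ by
\[
 \vartheta\sqrt{1-(1-\vartheta^2)\nu_r^2}\le1-(1-\vartheta^2)\nu_r ,
\]
where the inequality is Cauchy--Schwarz. The field $(1-\vartheta^2)\theta$ has divergence $N(1-\vartheta)/|x|$, and it equals $\theta$ on $\{y=M\}$. The divergence theorem on $E'$ therefore gives
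\begin{equation}\label{eq:split}
 \Per(E)\ge\Per(F)+\Per(\Psi(E'))+N\int_{E'}\frac{1-\vartheta}{|x|}\,dx .
\end{equation}

Set $K=\log(1/\Sigma)$. Since $|\Psi(E')|\le\Sigma|B|$, the isoperimetric inequality yields
\[
 \Per(\Psi(E'))\ge n\Sigma^{-1/n}|\Psi(E')|\ge(N+K)\int_{E'}\vartheta^{1+2/N}dx .
\]
For $r\in[0,1]$ we have $r^{1+2/N}\ge r+\frac2Nr\log r\ge r-\frac1N$. Also
\[
 \frac{1-\vartheta}{|x|}=M^{-1/N}(1-\vartheta)^{1+2/N}\ge1-\vartheta-\frac3N .
\]
So the last two terms in \eqref{eq:split} add up to at least $\int_{E'}(N-4+K\vartheta^2)\,dx$. For $y\ge M+\xi$ we have $\vartheta\ge\xi/8$. Hence $K\vartheta^2\ge5$ there, if $\eps_0$ is small in terms of $\xi$. We conclude that
\begin{equation}\label{eq:outer}
 nD=\frac{\Per(E)-N|E|}{|B|}-1\ge\mathcal L(F)+\frac{|E'|}{|B|}-5\xi\Sigma,\qquad\mathcal L(F):=\frac{\Per(F)-N|F|}{|B|}-1 .
\end{equation}

\emph{Step 2: the inner part.} Let $F_\theta=\{y>0:y^{1/N}\theta\in F\}$, and define on the sphere
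\[
 Y=|F_\theta|,\qquad v=\sqrt{\max\{Y,1/16\}},\qquad\sigma=\int_{F_\theta\triangle(0,1)}|y-1|\,dy .
\]
Let $\Pi$ be the orthogonal projection onto spherical harmonics of degree at most one. We claim that
\begin{equation}\label{eq:inner}
 \mathcal L(F)\ge c\langle\sigma\rangle-C\|\Pi(v-1)\|^2 .
\end{equation}
Every term except the perimeter is continuous under $L^1$ convergence of subsets of $\{y<4\}$. By approximation, we may thus assume that $F\subset\{y<4\}$ is a polyhedron, with no face in a hyperplane through the origin.

Almost every ray meets $\partial F$ at points $y_1>y_2>\cdots$, and we set missing $y_i$ equal to zero. The function $Y=y_1-y_2+\cdots$ is Lipschitz, and $\sum_iy_i\ge Y+2y_2$. For any measurable tangent field $T$ with $|T|\le1$,
\[
 \frac{\Per(F)}{\Per(B)}=\Big\langle\sum_i\sqrt{y_i^2+|\nabla y_i|^2/N^2}\Big\rangle\ge\Big\langle(Y+2y_2)\sqrt{1-|T|^2}+\frac{T\cdot\nabla Y}N\Big\rangle .
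\]
Since $(y_2,y_1)\subset F_\theta\subset(0,y_1)$ up to endpoints, the sets $F_\theta\setminus(0,Y)$ and $(0,Y)\setminus F_\theta$ both have measure at most $y_2$. Hence
\begin{equation}\label{eq:holes}
 \int_{F_\theta}y^{1/N}dy\le\int_0^Yy^{1/N}dy+4^{1/N}y_2,\qquad\sigma\le\tfrac12(Y-1)^2+6y_2 .
\end{equation}
Using $\int_0^1y^{1/N}dy=1-1/n$, we find
\begin{equation}\label{eq:calibration}
 \frac{\mathcal L(F)}n\ge\Big\langle\big(2\sqrt{1-|T|^2}-4^{1/N}\big)y_2-Y\big(1-\sqrt{1-|T|^2}\big)+\frac{T\cdot\nabla Y}N-\int_1^Y(y^{1/N}-1)\,dy\Big\rangle .
\end{equation}

We first bound the last term. The function $r\mapsto r^2\log r^2-r^2+1$ vanishes to second order at $1$. Its second derivative is $4+4\log r\le4+4(r-1)_+$. So it is at most $\frac83(r-1)^2$ on $[0,2]$. On $[0,1/4]$ it is at most $1\le\frac83(3/4)^2$. Thus, for large $N$,
\[
 N\int_1^Y(y^{1/N}-1)\,dy\le4^{1/N}(Y\log Y-Y+1)\le3(v-1)^2 .
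\]

Next we choose $T$. Let $\phi$ solve $-\Delta_{\mathbb S^N}\phi=v-\langle v\rangle$. The sphere has Ricci curvature $N-1$. By the reverse local Poincar\'e inequality \cite[Theorem~4.7.2]{BGL}, its heat semigroup $H_t$ satisfies
\[
 |\nabla H_tv|^2\le\frac{N-1}{e^{2(N-1)t}-1}\,\|v\|_\infty^2 .
\]
Integrating $|\nabla H_tv|$ over $t>0$ gives $|\nabla\phi|\le C/\sqrt N$. Take
\[
 T=4v^{-1}\one_{\{Y>1/16\}}\nabla\phi .
\]
Then $|T|\le C/\sqrt N$. For large $N$, the coefficient of $y_2$ in \eqref{eq:calibration} is at least $1/2$, and
\[
 Y\big(1-\sqrt{1-|T|^2}\big)\le9|\nabla\phi|^2,\qquad\langle T\cdot\nabla Y\rangle=8\langle\nabla v\cdot\nabla\phi\rangle=8\|v-\langle v\rangle\|^2 .
\]
Let $v_1$ be the component of $v$ of degree one, and $v_2$ the sum of its components of higher degree. The first two nonzero eigenvalues of the sphere are $N$ and $2N+2$. Hence $N\|\nabla\phi\|^2\le\|v_1\|^2+\frac12\|v_2\|^2$, and \eqref{eq:calibration} gives
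\begin{align*}
 \frac{\mathcal L(F)}n&\ge\frac{\langle y_2\rangle}2+\frac1N\Big(\frac72\|v_2\|^2-\|v_1\|^2-3\|v-1\|^2\Big)\\
 &\ge\frac{\langle y_2\rangle}2+\frac1N\Big(\frac12\|v-1\|^2-\frac92\|\Pi(v-1)\|^2\Big).
\end{align*}
Since $|Y-1|\le3|v-1|$, the second inequality in \eqref{eq:holes} now proves \eqref{eq:inner}.

\emph{Step 3: the low modes.} Return to the set $F$ of Step 1, and put $\Sigma'=\langle\sigma\rangle+|E'|/|B|$. Comparing the measures $dy$ and $y^{1/N}dy$, and separating the region $y<\sqrt\Sigma$, we get
\[
 c\Sigma\le\Sigma'\le C\sqrt\Sigma .
\]
The definition of $\sigma$ gives $(Y-1)^2\le2\sigma\le C$. Consequently $|v-1-\frac12(Y-1)|\le C\sigma$.

The weights $y^{1/N}$ and $y\one_{\{y<2\}}$ both differ from $1$ by at most $|y-1|$. Using the first weight and $|E|=|B|$, we obtain $|\langle Y-1\rangle|\le\Sigma'$. Using the second weight and \eqref{eq:center}, we obtain, for every linear function $\ell$ with $\|\ell\|=1$,
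\[
 |\langle(Y-1)\ell\rangle|\le\langle\sigma|\ell|\rangle\le\langle\sigma^{4/3}\rangle^{3/4}\langle\ell^4\rangle^{1/4}\le C\langle\sigma\rangle^{3/4}.
\]
Here we used $\langle\ell^4\rangle=3n/(n+2)\le3$. The same bounds hold for $v-1$, up to a constant. Therefore $\|\Pi(v-1)\|^2\le C(\Sigma')^{3/2}$. Combining \eqref{eq:outer} and \eqref{eq:inner},
\[
 nD\ge c\Sigma'-C(\Sigma')^{3/2}-C\xi\Sigma' ,
\]
with constants independent of $\xi$. Choosing first $\xi$ and then $\eps_0$ small proves \eqref{eq:local}. In particular, the proposition holds when $\cA(E)\le\eps_0$.

\emph{Step 4: large asymmetry.} Suppose that $\cA(E)>\eps_0$. Let $H$ be a half-space and $\varsigma$ the reflection in its boundary. The polarization $E^H$ agrees with $E\cup\varsigma E$ in $H$, and with $E\cap\varsigma E$ outside $H$. Polarization preserves volume and does not increase perimeter, and a suitable sequence of successive polarizations of $E$ converges in $L^1$ to a ball \cite{BS}.

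For a bounded set, $E^H$ depends continuously in $L^1$ on translations of $H$, and it equals $E$ when $H\supset E$. Each polarization in the sequence is therefore reached along a continuous path of bounded sets with volume $|E|$ and perimeter at most $\Per(E)$. By \eqref{eq:Alip}, one of these sets has asymmetry exactly $\eps_0$. Applying the case already proved to that set gives $nD\ge c\eps_0^2\ge c\eps_0^2\cA(E)^2/4$.
\end{proof}

\end{document}
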